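# Almost-linear deterministic lifting with a constant-size gadget

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\delta>0$ we construct a fixed finite gadget $g$ such that every search problem $f$ on any number $n$ of bits satisfies $\mathsf{DT}(f)=O(\mathsf{CC}(f\circ g^n)^{1+\delta})$. Consequently, up to an arbitrarily small loss in the exponent, the simulation theorem for inner product holds for every sufficiently large constant gadget length, with no restriction on the arity of $f$.

## 1. Introduction

A *search problem* $f$ assigns a nonempty set of valid answers to each $z\in\{0,1\}^n$. This includes total and partial functions. In $f\circ g^n$, Alice and Bob must find an answer for $z=(g(x_i,y_i))_{i\le n}$. We write $\mathsf{DT}$ for decision-tree depth and $\mathsf{CC}$ for deterministic communication complexity.

**Previous results.** Raz and McKenzie [RM] and Göös, Pitassi and Watson [GPW] lifted $\mathsf{DT}$ to $\mathsf{CC}$ using Indexing with $\mathrm{poly}(n)$ positions. Chattopadhyay, Koucký, Loff and Mukhopadhyay [CKLM], and independently Wu, Yao and Yuen [WYY], proved
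$$\mathsf{CC}(f\circ \mathrm{IP}_b^n)=\Theta(b\cdot\mathsf{DT}(f))\qquad\text{when } b\ge C\log n.$$
This was extended to gadgets of inverse-polynomial discrepancy [CFKMP, MM]. Lovett, Meka, Mertz, Pitassi and Zhang [LMMPZ] reduced Indexing to $O(n\log n)$ positions, and gave a version whose size scales polynomially with $\mathsf{DT}(f)$.

All these gadgets grow with $f$. Whether a sublogarithmic or constant-size inner-product gadget suffices was asked in [GLMWZ]. Beame and Koroth [BK] showed that the usual entropy invariants fail below logarithmic size.

Constant-size gadgets were known to lift weaker measures, such as degree [She] and critical block sensitivity [HN, GP]. They also work against restricted protocols [BK, CMSS] and for particular outer functions [Pab]. For *total Boolean* $f$, the inequality $\mathsf{DT}\le \mathrm{bs}\cdot\deg$ [Mid] then gives a lower bound of $\Omega(\mathsf{DT}(f)^{1/2})$; see also [AFS, Iye]. For general partial functions and search problems, to my knowledge, no polynomial relation was known.

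**New results.**

**Theorem 1.** For every $\delta\in(0,1]$ there are an explicit finite gadget $g$ and a constant $C$ such that, for every $n$ and every search problem $f$ on $n$ bits,
$$\mathsf{DT}(f)\le C\cdot \mathsf{CC}(f\circ g^n)^{1+\delta}.$$

**Corollary 2.** For every $\delta\in(0,1]$ there is $b_0$ with the following property. Let $b\ge b_0$, and let $G$ be inner product on $b$ bits, set intersection on $b$ bits, or Indexing with $2^b$ positions. Then for every $n$ and $f$,
$$\Omega_\delta\big((b\cdot\mathsf{DT}(f))^{1-\delta}\big)\le \mathsf{CC}(f\circ G^n)\le (b+1)\,\mathsf{DT}(f).$$

*Proof.* Let $b_0$ be the number of rows of $g$. Mapping rows to unit vectors and columns to their truth tables embeds $g$ into both inner product and set intersection on $b_0$ bits. Also $\mathrm{IP}_b$ embeds into Indexing with $2^b$ positions. So $G$ contains $h\circ g^k$, where $k=\lfloor b/b_0\rfloor$ and $h$ is $\mathrm{XOR}_k$ or $\mathrm{OR}_k$.

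An adversary who answers $0$ to the first $k-1$ queries in each group shows $\mathsf{DT}(f\circ h^n)\ge k\,\mathsf{DT}(f)$. Now apply Theorem 1. The upper bound is the trivial simulation. ∎

The theorem does not give the exactly linear bound, and the earlier theorems remain sharper when $b\ge C\log n$. The size of our gadget is a tower of height $O(1/\delta)$.

**Outline.** We keep each player's input coupled with an *exactly uniform* vector close to it. The two vectors can be coupled with any prescribed difference, so every value of the unqueried bits remains possible.

After a bit is sent, the speaker chooses what to query by minimizing an entropy functional. Minimality forces the remaining irregularities of her input to be spread out. A constant number of smoothing steps then removes them. Minimality also lets her choice of queries be hidden inside a uniform vector, so the listener can absorb it.

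Several ingredients adapt known ideas:

- the potential descends from thickness [RM, CKLM];
- sequential couplings go back to Marton [Mar];
- Lemma 3 iterates the spread intersecting example of [ALWZ], and our repeated error reduction resembles the main argument there;
- Lemma 6 uses fingerprints, as in the container method [BMS];
- Claim B uses the entropic form of hypercontractivity [CC], in the spirit of the measure decompositions in [Aus].

## 2. The gadget and basic tools

Put
$$L=\lceil 15/\delta\rceil,\quad \ell_1=L+2,\quad \ell_2=3L+3,\quad \ell_3=4L+5,\quad q=8\ell_3+2.$$
The letter $K$ denotes constants depending only on $L$, which may change from line to line. A parameter $r>0$ is chosen **last**, small enough in terms of $L$. No $K$ depends on $r$ or on the block length $m$ below.

### 2.1 The gadget

**Lemma 3.** For all $r>0$ and $\ell\ge1$ there are $m$ and a distribution $\nu$ on subsets of $[m]$ such that $\Pr_{R\sim\nu}[A\subseteq R]\le r^{|A|}$ for all $A$, and any $\ell$ sets in the support of $\nu$ have a common element.

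*Proof.* Take an integer $w\ge\ell/r$. Define, for $j=\ell,\dots,1$, the numbers $s_j=m_{j+1}\cdots m_\ell$ and $m_j=w^{s_j}$. Let $[m]$ be the leaves of the depth-$\ell$ tree whose nodes at depth $j-1$ have $m_j$ children. Every internal node independently chooses a uniform child. Let $R_j$ consist of the leaves below the chosen nodes of depth $j$, and let $R=\bigcup_jR_j$.

The event $A\subseteq R_j$ prescribes at least $|A|/s_j$ choices, so it has probability at most $w^{-|A|}$. The $R_j$ are independent, so a union bound gives $\Pr[A\subseteq R]\le(\ell/w)^{|A|}$. Given $\ell$ samples, descend the tree using the $j$-th sample's choice at step $j$. The resulting leaf lies in all of them. ∎

Fix such $m,\nu$ for $\ell=4\ell_3$. For $x,y\in\mathbb Z_q^m$, write $x\sim_k y$ if there are $k$ sets in the support of $\nu$ such that $x_e,y_e$ have cyclic distance at most $k$ for every $e$ in their intersection. Then $x\sim_k y\sim_{k'}y'$ implies $x\sim_{k+k'}y'$. Define
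$$g(x,y)=1\iff x\sim_{2\ell_3} y+\tfrac q2\mathbf 1.$$
Since $y\sim_{4\ell_3}y+\frac q2\mathbf 1$ is impossible, for both $z\in\{0,1\}$ we have
$$x\sim_{2\ell_3}y+z\tfrac q2\mathbf 1\ \Longrightarrow\ g(x,y)=z.\tag{1}$$

An input has *positions* $[n]\times[m]$, listed in a fixed order and grouped into $n$ *blocks*. We apply $\sim_k$ blockwise. A set of positions is *admissible* on a union of blocks if its trace on each of them is in the support of $\nu$. A *noise set* is drawn from $\nu$ independently in each block. A *noisy copy* of a vector keeps its symbols on a fresh noise set and replaces the others by fresh uniform symbols.

### 2.2 Entropy

All random variables have finite range, and logarithms are natural. "Generated from $Z$" means produced from $Z$ using fresh independent randomness. We write $P$ for the underlying law, $u$ for a uniform law, and $\bar C$ for the complement of $C$ in the current index set.

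The *deficiency* $D(X\mid\omega)$ is the expected Kullback–Leibler divergence of the law of $X$ given $\omega$ from a reference law. The reference is uniform for vectors and is the noise-set law for admissible sets. For a pair $(R,Y_R)$ it is a noise set carrying uniform symbols. Index sets may be random if $\omega$ determines them.

Deficiency is nonnegative, obeys the chain rule, and does not increase under reference-preserving maps. Also
$$D(X\mid\omega,\zeta)=D(X\mid\omega)+I(\zeta;X\mid\omega).$$
By the chain rule, $D(N_C\mid N_{\bar C},\omega)$ increases with $C$. We use the Gibbs variational formula
$$\log \mathbb E_Pe^h=\max_Q\big(\mathbb E_Qh-\mathrm{KL}(Q\|P)\big).$$

**Deviations.** If $(N_e)$ is adapted to a filtration $(\mathcal F_e)$, its *deviations* are
$$d_e=\|P(N_e\in\cdot\mid\mathcal F_{e-1})-u\|_1^2,\qquad d(C)=\sum_{e\in C}d_e.$$
Pinsker's inequality gives $\mathbb Ed_e\le2D(N_e\mid\mathcal F_{e-1})$.

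Let $d^Q$ be the deviations under $Q\ll P$. By Pinsker and the chain rule, the squared distances between the conditional laws under $P$ and $Q$ have total $Q$-expectation at most $2\mathrm{KL}(Q\|P)$. Hence, for every fixed $C$,
$$\mathbb E_Qd(C)\le2\mathbb E_Qd^Q(C)+4\mathrm{KL}(Q\|P),\tag{2}$$
and likewise with $d,d^Q$ exchanged. For the filtration $(\omega,N_{\le e})$ this gives
$$\mathbb E_Qd(C)\le4D_Q(N_C\mid N_{\bar C},\omega)+4\mathrm{KL}(Q\|P).\tag{3}$$

**Rare flags.** Given a law $Q\ll P$ for $Z$ and small $\theta>0$, generate a bit $\zeta$ with $\Pr[\zeta=1\mid Z]=\theta Q(Z)/P(Z)$. Then $\Pr[\zeta=1]=\theta$, and $Z$ has law $Q$ given $\zeta=1$. For every function $Z'$ of $Z$,
$$I(\zeta;Z')=\theta\,\mathrm{KL}(Q_{Z'}\|P_{Z'})+O(\theta^2).\tag{4}$$

### 2.3 Hypercontractivity

We use two standard facts [OD, Chapters 9–10]. First, for every $a\ge2$ and $p\in(1,2)$ there is $\rho\in(0,1)$ such that, in every dimension, all $h:\mathbb Z_a^F\to\mathbb C$ satisfy
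$$\sum_\chi\rho^{|\chi|}|\hat h(\chi)|^2\le\|h\|_p^2.\tag{5}$$
Here $|\chi|$ is the size of the support of the character $\chi$. Second, a tensor product of Markov operators with $p\to2$ norm at most $1$ has the same property.

Call a channel $S\to S'$, together with its input law, *contracting* if $\|\mathbb E[h(S)\mid S']\|_2\le\|h(S)\|_{4/3}$ for all $h$. Taking a noisy copy multiplies $\hat h(\chi)$ by $\Pr[\operatorname{supp}\chi\subseteq R]\le r^{|\chi|}$. So for small $r$ it is contracting on a uniform input.

**Lemma 4.** Fix $a$ and $\eta\in(0,1)$. For small enough $r$, every jointly distributed $Y\in\mathbb Z_a^J$ and admissible $R\subseteq J$ satisfy
$$D(R,Y_R)\le\eta D(Y)+2D(R\mid Y).$$

*Proof.* Let $G^2$ be the density of $(R,Y_R)$ relative to its reference, with $G\ge0$. Let $\varphi(y)$ be the average of $G(R,y_R)$ over a noise set $R$. Let $p$ be conjugate to $2/\eta$.

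By (5), the map $h\mapsto\mathbb E_u[h\mid R,y_R]$ has $p\to2$ norm at most $1$. Its adjoint sends $G$ to $\varphi$, so $\|\varphi\|_{2/\eta}\le1$. Applying the variational formula twice,
$$\tfrac12D(R,Y_R)=\mathbb E\log G\le D(R\mid Y)+\mathbb E\log\varphi(Y)\le D(R\mid Y)+\tfrac\eta2D(Y).\qquad∎$$

## 3. The potential

For $X\in\mathbb Z_q^F$, define
$$\Psi(X\mid\omega)=\min_B\big[D(B\mid X,\omega)+D(B\mid X+B,\omega)\big],\qquad \Phi(X\mid\omega)=D(X\mid\omega)+\Psi(X\mid\omega).$$
The minimum is over *witnesses* $B\in\{0,1\}^F$ generated from $(X,\omega)$. It is attained separately for each value of $\omega$. Both quantities vanish when $X$ is uniform given $\omega$.

**Lemma 5.**

(a) $\Psi(X\mid\omega)\le\Psi(X\mid\omega,\zeta)\le\Psi(X\mid\omega)+I(\zeta;X\mid\omega)$.

(b) Let $B$ be an optimal witness and $N=X+B$. Let $\zeta$ be arbitrary, and let $(\omega,\zeta)$ determine $C\subseteq F$. There is $\Gamma\ge0$ such that
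$$\Psi(X_{\bar C}\mid\omega,\zeta,X_C)\le\Psi(X\mid\omega)+2I(\zeta;X,B\mid\omega)-\Gamma,$$
$$D(B_C\mid X,\omega,\zeta)\le\Gamma,\qquad D(N_C\mid N_{\bar C},\omega,\zeta)\le4q^2\Gamma.$$

In particular, moving coordinates into the conditioning never increases $\Psi$ or $\Phi$, and $D(N\mid\omega)\le4q^2\Psi(X\mid\omega)$.

*Proof.* (a) The first inequality holds because conditioning increases deficiency. For the second, take an optimal $B$ independent of $\zeta$ given $(X,\omega)$. The first term of $\Psi$ is unchanged. The second increases by at most $I(\zeta;X,B\mid\omega)=I(\zeta;X\mid\omega)$.

(b) We first show that every joint law satisfies
$$D(X,B)\le4q^2\big[D(B\mid X)+D(B\mid N)\big].\tag{6}$$
For one coordinate, arrange the $2q$ pairs in the cycle $(0,0),(0,1),(1,0),(1,1),\dots$. Let $s$ be the sum of the absolute differences of consecutive probabilities. Pinsker gives $s^2\le4[D(B\mid X)+D(B\mid N)]$. Each probability is within $s/2$ of $1/(2q)$. Bounding KL by the $\chi^2$ divergence gives $D(X,B)\le q^2s^2$.

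For vectors, apply this conditionally on $(X,B)_{<e}$ and sum. Here we use $D(B\mid X)\ge\sum_eD(B_e\mid X_e,(X,B)_{<e})$ and the same inequality for $N$. This proves (6).

Conditioning on $\zeta$ raises the cost of the witness $B$ by at most $2I(\zeta;X,B\mid\omega)$. Suppress the conditioning on $(\omega,\zeta)$ and set
$$\Gamma=D(B_C\mid X,B_{\bar C})+D(B_C\mid N).$$
By the chain rule, the cost of $B$ equals
$$\Gamma+D(B_{\bar C}\mid X)+D(B_{\bar C}\mid N,B_C).$$
The last two terms are at least the cost of $B_{\bar C}$ as a witness for $X_{\bar C}$ given $X_C$. This proves the first inequality, and the second is immediate. Finally,
$$\Gamma\ge D(B_C\mid X_C,N_{\bar C})+D(B_C\mid N_C,N_{\bar C}),$$
so (6), applied given $N_{\bar C}$, proves the third. ∎

## 4. Making a source uniform

In this section $a\in\{q,q(L+1)\}$, $\kappa\ge1$, and $0<\varepsilon\le1$. A random set $T$ is *$(\kappa,\varepsilon)$-spread* if $\mathbb Ee^{|T\cap C|/\kappa}\le e^{\varepsilon|C|}$ for all fixed $C$. Equivalently, for all $C$ and $Q\ll P$,
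$$\mathbb E_Q|T\cap C|\le\kappa\big(\mathrm{KL}(Q\|P)+\varepsilon|C|\big).$$
A vector $N$ is *$(\kappa,\varepsilon)$-thick given $\omega$* if, for all $C$ and $Q\ll P$,
$$D_Q(N_C\mid N_{\bar C},\omega)\le\kappa\big(\mathrm{KL}(Q\|P)+\varepsilon|C|\big).$$

### 4.1 Noise hides spread errors

**Lemma 6.** Let $U\in\mathbb Z_a^F$ be uniform and independent of $S$. Let $X$ agree with $U$ outside a $(\kappa,\varepsilon)$-spread set $T$. Let $S'$ be generated from $S$ by a contracting channel, and let $\tilde X$ be a noisy copy of $X$. If $r$ is small enough in terms of $a$ and $\kappa$, then
$$D(\tilde X\mid S')\le\varepsilon^{1/5}\,\mathbb E|T|.$$

*Proof.* First assume $|T|\le k$ always. Put $p_A=\Pr[A\subseteq T]$ and $\lambda=1/(4\kappa)$.

*Step 1: Fourier expansion.* For a character $\psi$ with support $A$, let
$$h_\psi=\prod_{e\in A}\big(\psi_e(X_e-U_e)-1\big).$$
Then $\|h_\psi\|_{4/3}^2\le4^{|A|}p_A^{3/2}$. Also $\chi(X)=\chi(U)\sum_\psi h_\psi$, where $\psi$ ranges over the $2^{|\chi|}$ restrictions of $\chi$.

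Take $\rho$ from (5) with $p=4/3$. Tensoring (5) with the channel $S\to S'$ and applying the result to $\mathbb E[h_\psi\mid U,S]$ gives
$$\sum_\chi\rho^{|\chi|}\,\mathbb E\big|\mathbb E[\chi(U)h_\psi\mid S']\big|^2\le\|h_\psi\|_{4/3}^2.$$
Choose $2r\le\rho\lambda/(4a)$. By Jensen and Parseval, and then Cauchy–Schwarz over the restrictions of $\chi$,
$$e^{D(\tilde X\mid S')}\le\sum_\chi r^{|\chi|}\,\mathbb E\big|\mathbb E[\chi(X)\mid S']\big|^2\le\sum_\psi\Big(\frac{\lambda}{4a}\Big)^{|\psi|}\|h_\psi\|_{4/3}^2\le\sum_A\lambda^{|A|}p_A^{3/2}.$$

*Step 2: fingerprints.* Let $\theta=\varepsilon^{4/5}$. For each $A$ with $p_A>0$, choose a maximal $H\subseteq A$ with $p_H\le\theta^{|H|}$. Then
$$A\setminus H\subseteq C_H:=\{e\notin H:p_{H\cup\{e\}}>\theta p_H\},\qquad |C_H|\le k/\theta.$$
The sets assigned to $H$ contribute at most
$$\lambda^{|H|}p_H^{1/2}\,\mathbb E\big[1_{H\subseteq T}(1+\lambda)^{|T\cap C_H|}\big]\le\lambda^{|H|}p_H^{5/4}e^{\varepsilon k/(4\theta)},$$
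by Hölder's inequality and spreadness. Moreover $p_H^{5/4}\le\theta^{|H|/4}p_H$, and
$$\sum_H(\lambda\theta^{1/4})^{|H|}p_H\le(1+\lambda\theta^{1/4})^k.$$
Therefore $D(\tilde X\mid S')\le(\lambda+\frac14)\varepsilon^{1/5}k\le\varepsilon^{1/5}k/2$.

*Step 3: removing the size bound.* Take $j$ independent copies. All hypotheses are preserved. Whenever the total size of $T$ exceeds $k=2j\,\mathbb E|T|$, replace $X$ by $U$ and $T$ by $\emptyset$. This event has probability $o(1)$, so by Fano's inequality the deficiency changes by $o(j)$. Apply the bounded case, divide by $j$, and let $j\to\infty$. ∎

### 4.2 Smoothing

**Balancing rule.** Let $N\in\mathbb Z_a$ have law $p$, and put $d=\|p-u\|_1^2$. We draw a bit $B$ with $\Pr[B=1\mid N=x]=\beta(x)$. If $d>(8a)^{-2}$, declare an *error* and use $\beta=1/2$. Otherwise use
$$\beta(x)=\frac1{p(x)}\Big(\frac1{2a}+\sum_{y=0}^x\big(p(y)-\tfrac1a\big)\Big).$$
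In both cases $|\beta(x)-\frac12|\le2a\sqrt d$. If there is no error, $N+B$ is exactly uniform, because
$$p(x)(1-\beta(x))+p(x-1)\beta(x-1)=1/a.$$

**Smoothing process.** The input is a pair $(\omega,N)$ with $N\in\mathbb Z_a^F$, and a *side chain* $S_0,\dots,S_L$. Here $S_0$ is a function of $\omega$, and $S_{t+1}$ is generated from $S_t$. Set $N^0=N$. For $t=0,\dots,L-1$:

1. For each $e$, independently draw $B^{t+1}_e$ by applying the balancing rule to the law of $N^t_e$ given $(S_t,N^t_{<e})$. Call the deviation of this law $d^t_e$.
2. Let $N^{t+1}$ be a noisy copy of $N^t+B^{t+1}$.

**Proposition 7.**

(a) For all $C$, $t<L$ and $Q\ll P$,
$$\mathbb E_Qd^t(C)\le K\big(D_Q(N_C\mid N_{\bar C},\omega)+\mathrm{KL}(Q\|P)\big).$$
This remains true if $P$ is conditioned on a value of $S_L$.

(b) Suppose $N$ is $(\kappa,\varepsilon)$-thick given $\omega$, every $S_t\to S_{t+1}$ is contracting, and $r$ is small enough in terms of $L$ and $\kappa$. Then
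$$D(N^L\mid S_L)\le K\varepsilon^{L/5}D(N\mid\omega).$$

*Proof.* (a) Let $\bar d^t$ be the deviations of $N^t$ for the following finer filtration. It starts with $\omega$, the side chain and all noise sets. At step $e$ it reveals all symbols and bits at position $e$.

The $\bar d^0_e$ equal the deviations of $N$ for the filtration $(\omega,N_{\le e})$. So (3) bounds $\mathbb E_Q\bar d^0(C)$ as required.

Under $Q$, passing to a coarser filtration decreases expected deviations, by convexity. Applying (2) on both sides of this comparison gives
$$\mathbb E_Qd^t(C)\le4\mathbb E_Q\bar d^t(C)+12\mathrm{KL}(Q\|P).$$
The fine past determines the balancing rule at $e$, and adding a fair bit preserves uniformity. Hence
$$\sqrt{\bar d^{t+1}_e}\le\sqrt{\bar d^t_e}+4a\sqrt{d^t_e}.$$
Induction on $t$ proves the bound.

Finally, $N^t$ is independent of $S_L$ given $S_t$, and $N$ is independent of $S_L$ given $\omega$. So conditioning on $S_L$ changes none of the conditional laws used.

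(b) Fix $t$, and let $T$ be the set of errors at that stage. Since $|T\cap C|\le64a^2d^t(C)$, part (a) shows that $T$ is $(K\kappa,\varepsilon)$-spread. Pinsker gives $\mathbb E|T|\le128a^2D(N^t\mid S_t)$.

Let $U$ equal $N^t+B^{t+1}$ outside $T$ and be fresh uniform on $T$. Each $U_e$ is uniform given $(S_t,N^t_{<e},U_{<e})$. So $U$ is uniform and independent of $S_t$. Lemma 6 gives
$$D(N^{t+1}\mid S_{t+1})\le128a^2\varepsilon^{1/5}D(N^t\mid S_t).$$
Iterate, starting from $D(N\mid S_0)\le D(N\mid\omega)$. ∎

### 4.3 Absorbing arbitrary values on a random set

**Lemma 8.** Let $U\in\mathbb Z_q^F$ be uniform. Let $\Pi\subseteq F$ contain each position independently with probability $1/q$, independently of $U$. Let $V$ be any random vector agreeing with $U$ outside $\Pi$. Then one can generate $B\in\{0,1\}^F$ from $V$ so that $V+B$ is uniform and
$$D(B\mid V)\le q\,\mathbb E|\{e:V_e\ne U_e\}|.$$

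*Proof.* By the minimax theorem and the variational formula, the least feasible value of $D(B\mid V)$, taken to be infinite if there is none, equals
$$\min_B\sup_h\big[D(B\mid V)-\mathbb Eh(V+B)+\mathbb E_uh\big]=\sup_h\big[\mathbb E_uh-\mathbb E\log\mathbb E_be^{h(V+b)}\big],\tag{7}$$
where $b$ is a uniform bit vector.

For $h:\mathbb Z_q\to\mathbb R$, put $h^+(x)=\log\frac{e^{h(x)}+e^{h(x+1)}}2$ and $\Delta=\max h-\min h$. Since $\sum_x|h(x+1)-h(x)|\ge2\Delta$, convexity gives
$$\mathbb E_uh^+-\mathbb E_uh=\mathbb E_x\log\cosh\frac{h(x+1)-h(x)}2\ge\log\cosh\frac\Delta q\ge\frac{(\Delta-q)_+}q.\tag{8}$$
Also, for every $y$,
$$\min_x\big(h^+(x)+q1_{x\ne y}\big)\ge h^+(y)-(\Delta-q)_+.\tag{9}$$

Now identify $F$ with $[k]$ and fix $h=h_k:\mathbb Z_q^k\to\mathbb R$. Define backwards
$$h_{e-1}(w_{<e})=\min_x\big(h_e(w_{<e},\cdot)^+(x)+q1_{x\ne U_e}\big),$$
where $x$ is unrestricted if $e\in\Pi$, and $x=U_e$ otherwise.

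The function $h_e$ depends on $(U,\Pi)$ only at positions after $e$. The loss in (9) occurs with probability $1/q$, so (8) pays for it. Thus $\mathbb Eh_0\ge\mathbb E_uh$. Choosing $x=V_e$ at each step shows
$$h_0\le\log\mathbb E_be^{h(V+b)}+q\,|\{e:V_e\ne U_e\}|.$$
Taking expectations bounds (7). ∎

## 5. The simulation

Let $F$ be the union of the unqueried blocks. A player's *state* consists of:

- a random input $X$;
- a uniform vector $W\in\mathbb Z_q^F$, jointly distributed with $X$;
- a fixed *anchor* $\alpha$ on the queried blocks.

Write $\omega$ for the restriction of $X$ to the queried blocks. The state's potential is $\Phi(X_F\mid\omega)$. It *fails at radius $\ell$* on the event that $X_F\not\sim_\ell W$ or $\omega\not\sim_{\ell_3}\alpha$.

The state is *receptive* if the following holds whenever $(\xi,V)$ is generated from $W$ and $\xi$ determines a union of blocks $J\subseteq F$:
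$$\Phi(X_{F\setminus J}\mid\omega,X_J,\xi,V)\le\Phi(X_F\mid\omega)+10\big(1+I(\xi;W)+I(V;W\mid W_J,\xi)\big).\tag{10}$$
By Lemma 5, the initial state, in which nothing is queried and $X=W$, is receptive.

**Lemma 9.** Let $X$ be any random input, and let $B^0$ be an optimal witness for $\Psi(X_F\mid\omega)$. Smooth $N=X_F+B^0$ using any side chain, and let $\hat N$ be a noisy copy of $N^L$. Condition on a value of $S_L$. Obtain a uniform $W$ by the standard maximal coupling, which either accepts $W=\hat N$ or draws $W$ afresh from the residual law. For small enough $r$, the state $(X,W)$ is receptive.

*Proof.* Conditioning on $S_L$ leaves the law of $(X,B^0)$ given $\omega$ unchanged, so $B^0$ stays optimal. Let $\mathcal Z$ collect all variables used to build $\hat N$. Let $\xi'$ be $\xi$ together with the acceptance bit of the coupling. Put
$$i=I(\xi';\mathcal Z)\le I(\xi;W)+1.$$
Lemma 5(b), with $\zeta=\xi'$ and $C=J$, supplies a number $\Gamma$. Together with Lemma 5(a), it bounds the left side of (10) by
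$$\Phi(X_F\mid\omega)+3i-\Gamma+2I(\hat N_J;X\mid\omega,X_J,\xi')+2I(V;\mathcal Z\mid\hat N_J,\xi').\tag{11}$$

On acceptance, $\hat N_J=W_J$. On rejection, $(\xi,V)$ is independent of $\mathcal Z$. So the last mutual information in (11) is at most $I(V;W\mid W_J,\xi)$.

Let $\mathbf B=(B^0,\dots,B^L)$, viewed as a vector over an alphabet of size $2^{L+1}$. Let $\sigma$ consist of all replacement symbols and all noise sets except the last. Let $R$ be the last noise set restricted to $J$. Since $\sigma$ is independent of $(X,B^0)$,
$$I(\sigma;X,B^0\mid\xi')\le i.\tag{12}$$
Given $\xi'$, the vector $\hat N_J$ is a function of $(X_J,\sigma,R,\mathbf B_R)$. The last noise set is independent of $(X,\sigma,\mathbf B)$. So (12) and Lemma 4 give
$$I(\hat N_J;X\mid\omega,X_J,\xi')\le i+D(R,\mathbf B_R\mid X,\sigma,\xi')\le3i+\eta D(\mathbf B_J\mid X,\sigma,\xi').\tag{13}$$

We bound the last deficiency one layer at a time. By Lemma 5(b) and (12), the layer $B^0_J$ contributes at most $\Gamma+i$.

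For $t\ge1$, condition on $X$, $\sigma$, the side chain and all earlier layers. The bits $B^t_e$ are then independent, with deviations at most $16q^2d^{t-1}_e$. The deficiency of a bit is at most its deviation. Applying (2) with $Q=P(\cdot\mid\xi')$ and averaging, layer $t$ contributes at most $32q^2\mathbb Ed^{t-1}(J)+4i$. Proposition 7(a), with the same $Q$, and Lemma 5(b) give $\mathbb Ed^{t-1}(J)\le K(\Gamma+i)$.

Thus $D(\mathbf B_J\mid X,\sigma,\xi')\le K(\Gamma+i)$. Choose $\eta$ with $2\eta K\le1$ and substitute (13) into (11). The terms containing $\Gamma$ cancel, which proves (10). ∎

Fix a protocol of cost $c$ for $f\circ g^n$. Pad it to exactly $2c$ one-bit rounds with alternating speakers. A *configuration* consists of a protocol node, a partial assignment $z$, and a state for each player, subject to:

- $\mathsf{DT}(f|_z)\ge\mathsf{DT}(f)-|z|$, where $|z|$ counts the queried bits;
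- on each queried block $i$, the anchors differ by $z_i\frac q2\mathbf 1$;
- the product of the supports of the two inputs lies in the node's rectangle;
- the listener's state is receptive.

Let $\Phi_{\rm sp},\Phi_{\rm li}$ be the two potentials. Let $\pi_{\rm sp}$ be the speaker's failure probability at radius $\ell_2$, and $\pi_{\rm li}$ the listener's at radius $\ell_1$. For parameters $M\ge1$ and $\varepsilon>0$, put
$$\Theta=\Phi_{\rm sp}+\Phi_{\rm li}+M(\pi_{\rm sp}+\pi_{\rm li})+\varepsilon|z|.$$

**Proposition 10.** There is a constant $K_*\ge1$, depending only on $L$, such that the following holds for small enough $r$. Suppose $K_*\varepsilon^{L/5}M^3\le1$. Every configuration with $\Theta\le M$ at an internal node can be advanced to a configuration at a child, with the roles exchanged and $\Theta'\le\Theta+K_*$.

*Proof of Theorem 1.* The case $c=0$ is trivial. Set $M=2cK_*+1$ and $\varepsilon=(K_*M^3)^{-5/L}$. Start with two initial states, so $\Theta=0$. Proposition 10 takes us to a leaf with $\Theta<M$. Hence $\pi_{\rm sp}+\pi_{\rm li}<1$ and $|z|\le M/\varepsilon$.

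Let $z'$ extend $z$. Couple the two uniform vectors so that they differ by $z'_i\frac q2\mathbf 1$ on each unqueried block. With positive probability neither state fails. By (1), the two inputs then have gadget values $z'$.

So the leaf's answer is valid for every extension of $z$, and $\mathsf{DT}(f|_z)=0$. Therefore
$$\mathsf{DT}(f)\le|z|\le M/\varepsilon=O(c^{1+15/L})=O(c^{1+\delta}).\qquad∎$$

## 6. Proof of Proposition 10

Let $(X,W)$ be the speaker's state. Put $A=q^8$ and $\Lambda=4+4A$. Fix $\tau\ge1$ with $2^\tau\ge M^2$.

### 6.1 An optimal plan

A *plan* consists of labels $\xi_0,\dots,\xi_\tau$ and a set $R$, jointly distributed with $(X,W)$, satisfying three conditions.

1. Each $\xi_j$ determines $\xi_{j+1}$ and a union of blocks $J_j$, with $F\supseteq J_0\supseteq\dots\supseteq J_\tau$. We take $\xi_{\tau+1}$ constant and $J_{\tau+1}=\emptyset$, and write $\xi=\xi_0$, $J=J_0$.
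2. The label $\xi$ determines the speaker's next bit and whether her state fails.
3. The set $R$ is admissible on $J$ and independent of $(X,W)$ given $(\xi,X_J)$.

Define
$$\mathcal F_j=(\xi_j,W_{J_{j+1}}),\qquad \Psi_j=\Psi(W_{F\setminus J_{j+1}}\mid\mathcal F_j),\qquad \mathcal I=I(\xi;X,W)+\sum_{j=0}^\tau2^j\Psi_j.$$
With $\omega'=(\omega,X_J)$, the *cost* of the plan is
$$D(X_F\mid\omega,\xi)+\Lambda\big[2D(R\mid X_J,\xi)-D(R,X_R\mid\xi)\big]+\Psi(X_{F\setminus J}\mid\omega',\xi)+A\mathcal I+\varepsilon\,\mathbb E|J|/m.$$

A minimum-cost plan exists. View a plan as a probability tree. Each node carries a set $J_j$ and a conditional law of $(X,W)$, and each leaf also carries a channel $X_J\to R$. Up to a constant, the cost is a probability-weighted sum of continuous functions of these data. By Carathéodory's theorem, we may bound the number of children of every node while preserving its law and the cost below it. The resulting trees form a compact set.

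Fix a minimum-cost plan. Compare it with the plan in which all sets are empty, all higher labels are constant, and $\xi$ holds just the two required bits. That plan costs at most $\Phi_{\rm sp}+(2+2A)\log4$.

By Lemma 4 with $\eta=1/\Lambda$, the $\Lambda$-term of our plan is at least $-D(X_J\mid\omega,\xi)$. Hence
$$\Phi(X_{F\setminus J}\mid\omega',\xi)+A\mathcal I+\varepsilon\,\mathbb E|J|/m\le\Phi_{\rm sp}+\Lambda\le KM.\tag{14}$$

**Refinement.** Let $\zeta$ be a bit independent of $R$ given $(\xi,X,W)$, and fix $C\subseteq F$. To *refine through level $k$*, append $\zeta$ to $\xi_0,\dots,\xi_k$. When $\zeta=1$, also add all blocks meeting $C$ to $J_0,\dots,J_k$, and extend $R$ by a fresh noise set on the new blocks. The result is a plan. By Lemma 5 and the basic properties of deficiency:

- the $\Lambda$-term does not increase, since $D(R\mid X_J,\xi)$ is unchanged and $D(R,X_R\mid\xi)$ can only grow;
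- each of $D(X_F\mid\omega,\xi)$, $\Psi(X_{F\setminus J}\mid\omega',\xi)$ and $I(\xi;X,W)$ increases by at most $I(\zeta;X,W\mid\xi)$;
- each $\Psi_j$ with $j\le k$ increases by at most $I(\zeta;W\mid\mathcal F_j)$, and the others are unchanged;
- the last term increases by at most $\varepsilon|C|\Pr[\zeta=1]$.

### 6.2 Three consequences of minimality

Let $B^0$ be an optimal witness for $\Psi(X_{F\setminus J}\mid\omega',\xi)$, and let $N=X_{F\setminus J}+B^0$.

**Claim A.** Given any value of $\xi$, the vector $N$ is $(K,\varepsilon)$-thick given $\omega'$.

*Proof.* Fix the value of $\xi$, a set $C\subseteq F\setminus J$, and a law $Q\ll P$ for $(\omega',N)$ given that value. Let $\zeta$ be a rare flag for $Q$, equal to $0$ for other values of $\xi$. Put $i=I(\zeta;\omega',N\mid\xi)$.

Refine through level $0$, using Lemma 5(b) for the term $\Psi(X_{F\setminus J}\mid\omega',\xi)$. The cost cannot decrease, so
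$$\frac{\Pr[\zeta=1]}{4q^2}\,D_Q(N_C\mid N_{\bar C},\omega')\le(3+2A)i+\varepsilon|C|\Pr[\zeta=1].$$
Divide by $\Pr[\zeta=1]$ and let it tend to zero, using (4). ∎

**Claim B.** Given any value of $\xi$, the channel $X_J\to(R,X_R)$ is contracting.

*Proof.* Generate a bit $\zeta$ from $(\xi,X_J,R)$ and append it to $\xi_0$, changing nothing else. This preserves condition 3. Put
$$i=I(\zeta;X_J,R\mid\xi),\qquad i_1=I(\zeta;X_J\mid\xi),\qquad i_2=I(\zeta;R,X_R\mid\xi).$$
The $\Lambda$-term changes by $\Lambda(2i-2i_1-i_2)$. Since $I(\zeta;X,W\mid\xi)=i_1$, the other terms increase by at most $(2+2A)i_1=\Lambda i_1/2$. Minimality gives $\frac34i_1+\frac12i_2\le i$.

Fix a value of $\xi$ and use rare flags. Every $Q\ll P$ for $(X_J,R)$ then satisfies
$$\tfrac34\mathrm{KL}(Q_{X_J}\|P_{X_J})+\tfrac12\mathrm{KL}(Q_{R,X_R}\|P_{R,X_R})\le\mathrm{KL}(Q\|P).$$
For positive $h(X_J)$ and $h'(R,X_R)$, take $Q\propto Phh'$. The variational formula gives
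$$\log\mathbb Ehh'=\mathbb E_Q\log h+\mathbb E_Q\log h'-\mathrm{KL}(Q\|P)\le\log\|h\|_{4/3}+\log\|h'\|_2.$$
The claim follows by duality. ∎

For the third claim, put $E_j=J_j\setminus J_{j+1}$ and $\mathcal G_j=(\xi_j,W_{J_j})$. Thus $\mathcal G_j$ determines $\mathcal F_j$, which determines $\mathcal G_{j+1}$.

Let $B^{(j)}$ be an optimal witness for $\Psi_j$. Form $B\in\{0,1\}^J$ by generating each $B_{E_j}$ from $\mathcal G_j$, according to the conditional law of $B^{(j)}_{E_j}$. Set $Z=W_J+B$.

For $e\in E_j$, let $p_e$ be the law of $Z_e$ given $\mathcal F_j$ and the earlier coordinates of $Z_{E_j}$. Let $d_e=\|p_e-u\|_1^2$. Call $e$ an *error* if $d_e>(8q)^{-2}$. Let $T$ be the set of errors outside $E_\tau$. Pinsker and Lemma 5 give $\mathbb Ed(E_j)\le8q^2\Psi_j$. Using (14) and $2^\tau\ge M^2$,
$$\mathbb Ed(J)\le8q^2\mathcal I,\qquad \mathbb E|T|\le512q^4\mathcal I,\qquad \Pr[\text{an error in }E_\tau]\le K/M.\tag{15}$$

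**Claim C.** Without conditioning on any label, $T$ is $(K,\varepsilon)$-spread.

*Proof.* Let $\mathcal H_j=(\mathcal G_j,B_{J_j})$. Fix $C\subseteq F$ and a bit $\zeta$ generated from $\mathcal H_0$. Put
$$i=I(\zeta;\mathcal H_0),\qquad i_j=I(\zeta;\mathcal G_j,B_{E_j}\mid\mathcal G_{j+2})\quad(j<\tau).$$
Given $\mathcal G_{j+2}$, the vector $B_{J_{j+2}}$ is independent of $(\mathcal G_j,B_{E_j})$. Hence $i_j\le I(\zeta;\mathcal H_j\mid\mathcal H_{j+2})$. Telescoping separately over even and odd $j$ gives $\sum_ji_j\le2i$.

Fix $j<\tau$. Generate $B^{(j)}$ from $(\xi_j,W)$. Then generate $\zeta_j$ from $(\mathcal G_j,B^{(j)}_{E_j})$ so that $(\zeta_j,\mathcal G_j,B^{(j)}_{E_j})$ has the law of $(\zeta,\mathcal G_j,B_{E_j})$. Data processing gives
$$I(\zeta_j;X,W\mid\xi)\le i,\qquad I(\zeta_j;W,B^{(j)}\mid\mathcal F_k)\le i_j\quad(k\le j+1).$$
The second bound uses that $\mathcal F_k$ determines $\mathcal G_{j+2}$.

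Refine through level $j+1$ with $\zeta_j$ and $C$. For $\Psi_j$ use Lemma 5(b), and call the resulting gain $\Gamma_j$. Minimality gives
$$A2^j\Gamma_j\le(2+A)i+5A2^ji_j+\varepsilon|C|\Pr[\zeta=1].$$
Now apply (3) to $Z_{E_j}$ for each value of $\mathcal F_j$, with $Q$ obtained by conditioning on $\zeta=1$. Averaging and using Lemma 5(b),
$$\mathbb E[\zeta\, d(C\cap E_j)]\le16q^2\Gamma_j+4i_j.$$
Sum over $j<\tau$. Since $\sum_j2^{-j}\le2$ and $\sum_ji_j\le2i$,
$$\mathbb E\big[\zeta\,|T\cap C|\big]\le K\big(i+\varepsilon|C|\Pr[\zeta=1]\big),$$
with $K$ independent of $\tau$. Taking $\zeta$ to be a rare flag proves the claim. ∎

### 6.3 Answering the queries and hiding them

Any queried bit has a value that lowers the remaining decision-tree depth by at most one. Fix a deterministic rule for choosing such values. Use it to extend $z$ to the blocks of $E_\tau,E_{\tau-1},\dots,E_0$, in that order. For $e\in J$ in block $i$, put $s_e=z_iq/2$. Then $\xi_j$ determines $s_{E_j}$.

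For $e\in J$, draw $B'_e$ by the balancing rule for $p_e$, and set
$$V_e=Z_e+B'_e+s_e.$$
On $F\setminus J$, let $V$ be fresh uniform. Let $U$ equal $V$, except that it is fresh uniform at all errors.

**The vector $U$ is uniform.** Process the levels from $\tau$ down to $0$. At level $j$, first reveal $\mathcal F_j$, and then reveal $(Z_e,B'_e,U_e)$ for $e\in E_j$ in order. Everything revealed at higher levels was generated from data in $\mathcal F_j$. So, given the history, $Z_e$ has law $p_e$ and $s_e$ is known. Hence $U_e$ is uniform given the history. Finally reveal $U_{F\setminus J}$. Each position is selected before its value is revealed, so every value of $U$ has probability $q^{-|F|}$.

**Claim D.** There is a uniform $W^*\in\mathbb Z_q^F$, jointly distributed with the variables above, such that $\Pr[W^*\not\sim_{2L+1}V]\le K/M$ and
$$I(\xi;W^*)+I(V_J;W^*\mid W^*_J,\xi)\le1282\,q^5\mathcal I+3.$$

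*Proof.* We first cover the errors that survive noise by an independent random set, and then apply Lemma 8.

*Covering.* Let $S_0=U$, and let $S_{t+1}$ be a noisy copy of $S_t$. These channels are contracting. Take $a=q(L+1)$. Let $N_*\in\mathbb Z_a^F$ be zero on $T$ and fresh uniform elsewhere. With $\omega_*=(T,U)$,
$$D_Q\big((N_*)_C\mid(N_*)_{\bar C},\omega_*\big)\le\mathrm{KL}(Q\|P)+\mathbb E_Q|T\cap C|\log a.$$
By Claim C, $N_*$ is $(K,\varepsilon)$-thick given $\omega_*$. Its deficiency given $\omega_*$ is $\mathbb E|T|\log a\le KM$.

Smooth $N_*$ using this side chain. For large enough $K_*$, Proposition 7(b) gives
$$D(N_*^L\mid S_L)\le K\varepsilon^{L/5}M\le M^{-2}.$$
By Pinsker, there is a uniform $G\in\mathbb Z_a^F$, independent of $S_L$, with $\Pr[G\ne N_*^L]\le1/M$. The set
$$\Pi=\{e:G_e\in\{0,\dots,L\}\}$$
is independent of $S_L$ and contains each position independently with probability $1/q$.

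Let $\mathcal R$ be the intersection of the $2L$ noise sets just used. If $G=N_*^L$, then $T\cap\mathcal R\subseteq\Pi$, because on $T\cap\mathcal R$ smoothing only adds $L$ bits to zero.

*Coupling.* Let $V'$ equal $V$ on $T\cap\mathcal R$ and $S_L$ elsewhere. Let $V''=V'$ if $G=N_*^L$, and $V''=S_L$ otherwise. Then $V''$ agrees with the uniform vector $S_L$ outside $T\cap\Pi$. Lemma 8 and (15) give a uniform $W^*=V''+B''$ with
$$D(B''\mid V'')\le512q^5\mathcal I.\tag{16}$$
If $G=N_*^L$ and $E_\tau$ has no error, then $V''$ agrees with $V$ on $\mathcal R$. This proves the closeness statement.

*Information.* Condition on $\xi$ and the $2L$ noise sets, and reveal positions in the order used above. Each coordinate of $V'$ is either $V_e$ with $e\in J$, or a fresh uniform symbol. The history determines which. Since $B'_e$ has conditional deficiency at most $16q^2d_e$,
$$D(V'\mid\xi)\le\sum_jD(Z_{E_j}\mid\xi,W_{J_{j+1}})+16q^2\,\mathbb Ed(J).$$
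The $j$-th summand is at most
$$D(W_{E_j}\mid\xi,W_{J_{j+1}})+D(B_{E_j}\mid\mathcal G_j).$$
The first terms sum to at most $I(\xi;W)$, and the second term is at most $\Psi_j$. So (15) gives $D(V'\mid\xi)\le129q^4\mathcal I$. The same argument applies to $S_L$. Conditioning also on the bit $1_{G=N_*^L}$ gives
$$D(V''\mid\xi)\le258q^4\mathcal I+2.$$

Outside $J$, the vector $V''$ equals $S_L$, which is uniform there given $(\xi,V_J,V'_J,(S_L)_J)$. Conditioning on the same bit gives
$$D(V''_{F\setminus J}\mid\xi,V_J,V''_J)\le1.$$
Finally, $B''$ is generated from $V''$, so the chain rule gives
$$I(\xi;W^*)\le D(V''\mid\xi)+D(B''\mid V''),$$
$$I(V_J;W^*\mid W^*_J,\xi)\le D(V''_{F\setminus J}\mid\xi,V_J,V''_J)+D(B''\mid V'').$$
Add these and use (16). ∎

### 6.4 The next configuration

We define a configuration for every possible value of $(\xi,X_J,V_J)$ and bound its expected cost. The label $\xi$ specifies the protocol child and the extension of $z$. Extend the old speaker's anchor by $V_J-s$ and the old listener's anchor by $V_J$.

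**The old listener.** Identify his uniform vector with $W^*$, and generate his input $Y$ from it according to his state. His new state is the law of $(Y,V_{F\setminus J})$ given $(\xi,V_J)$. The second component is exactly uniform.

Since $\ell_1+2L+1=\ell_2$, Claim D bounds his expected failure probability at radius $\ell_2$ by $\pi_{\rm li}+K/M$. By receptivity, Claim D and $12820q^5\le A$, his expected potential is at most
$$\Phi_{\rm li}+A\mathcal I+40.\tag{17}$$

**The old speaker.** Given $\xi$, take a fresh copy $X'$ of $X$. Define a new side chain by $S'_0=X'_J$ and the following step: apply the channel of Claim B, and then resample its input conditionally on its output.

Each step is contracting, preserves the law, and satisfies $S'_t\sim_1S'_{t+1}$. In particular, $(\xi,S'_L)$ has the law of $(\xi,X_J)$.

Apply the construction of Lemma 9 to $X'$ on $F\setminus J$, with this side chain and a copy of the witness $B^0$. Her new state is the resulting law of $(X',W')$, conditioned on $\xi$ and on $S'_L$ being the chosen value of $X_J$. By Lemma 9 it is receptive.

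Given $(\xi,X'_J)$, the variable $S'_L$ is independent of $X'$. Her expected potential is therefore exactly
$$\Phi(X_{F\setminus J}\mid\omega',\xi).\tag{18}$$
Claims A and B, Proposition 7(b), Lemma 5 and (14) give
$$D(\hat N\mid S'_L,\xi)\le K\varepsilon^{L/5}M\le M^{-2}.$$
So $W'=\hat N$ except with average probability at most $1/M$. When they are equal, $X'_{F\setminus J}\sim_{\ell_1}W'$.

Suppose $\xi$ records no failure. Then $X'$ is still $\ell_3$-close to her anchor on the previously queried blocks. On the newly queried blocks,
$$X'_J\sim_LX_J\sim_{\ell_2}W_J\sim_2V_J-s,$$
and $L+\ell_2+2=\ell_3$. Hence her expected failure probability at radius $\ell_1$ is at most $\pi_{\rm sp}+1/M$.

**Conclusion.** Both input supports have only shrunk, and the speaker's bit is constant on her new support. So every outcome is a configuration at a child, with the roles exchanged. Add (17) and (18), and apply (14) and the two failure bounds:
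$$\mathbb E\Theta'\le\Theta+\Lambda+40+K.$$
Some outcome attains this bound. Choose $K_*$ larger than $\Lambda+40+K$ and the constants in the two applications of Proposition 7(b). Finally choose $r$ to satisfy the finitely many smallness requirements, all of which depend only on $L$. This proves Proposition 10, and hence Theorem 1. ∎
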